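\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\ssv}{\mathsf S}
\newcommand{\avg}{\mathsf{avg}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}

\title{Sparse Singular Values of the Dirichlet Matrix and Their Applications: Large Values, Zero Density, and Moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

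\begin{abstract}
We bound the sparse singular values of the $T\times N$ Dirichlet matrix $(n^{it})$ on bounded coefficient vectors. That is, we ask how much of the mean square of a Dirichlet polynomial of length $N$ can lie on an $\eta$ fraction of $[0,T]$. The fourth moment gives a nontrivial bound when $T$ is polynomially larger than $\eta N^2$. For random matrices, Diakonikolas, Hopkins, Pensia and Tiegel lowered this threshold to $\eta^2N^2$ using sum-of-squares certificates. We prove the same bound for the Dirichlet matrix, assuming the Lindel\"of hypothesis for Dirichlet $L$-functions. Unconditionally, we lower the threshold to $\eta^{6/5}N^2$.

The unconditional theorem gives a new estimate for how often a Dirichlet polynomial exceeds $N^\sigma$. For \emph{every} $\sigma>1/2$, it saves a power over the classical mean value bounds in a range of lengths $N$. The estimate of Guth and Maynard requires $\sigma>7/10$. As applications, we improve the Ingham-type zero density estimate for $L$-functions of holomorphic cusp forms throughout $1/2<\sigma\le 3/4$, and we improve on interpolation for every moment of order $2<p<4$. The proof evaluates a sum over the solutions of $anm-qk=r$ twice, once modulo $k$ and once modulo $q$.
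\end{abstract}

\section{Introduction}

Consider the \emph{Dirichlet matrix}, with rows indexed by points $t\in[0,T]$, columns indexed by integers $N<n\le 2N$, and entries $n^{it}$. It sends a vector $b$ to the values of the Dirichlet polynomial
\[
D(t)=\sum_{N<n\le 2N}b_n\,n^{it}.
\]
We assume throughout that $|b_n|\le 1$ and $\sqrt T\le N\le T$, and we write $\Delta=N^2/T$.

\begin{problem}[Sparse singular values of the Dirichlet matrix]\label{prob:main}
How large is
\[
\ssv(\eta)=\sup_{b,W}\ \frac1{NT}\sum_{t\in W}|D(t)|^2,
\]
where $W$ ranges over the $1$-separated subsets of $[0,T]$ with at most $\eta T$ elements?
\end{problem}

This is the squared $\eta$-sparse singular value of the normalized matrix, tested on bounded vectors. Bounding the coefficients has been standard since Bourgain's counterexample for the $\ell_2$ normalization \cite{Bou91}. Problem~\ref{prob:main} is a form of the large value problem for Dirichlet polynomials, which underlies zero density estimates for $L$-functions \cite{Mon94,GM26}. Orthogonality gives $\ssv(\eta)\le T^{o(1)}$, so we call a bound \emph{nontrivial} if it is a negative power of $T$.

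Diakonikolas, Hopkins, Pensia and Tiegel \cite{DHPT24} studied the same quantity for a Gaussian matrix. Their sum-of-squares (SoS) certificates are nontrivial once $T$ is polynomially larger than $\eta^2N^2+N$. Low-degree lower bounds \cite{MW21} suggest that no efficient algorithm does better. Guth \cite{Gut25} has described the close parallel between the two problems. He also points out that, for the Dirichlet matrix, the century-old orthogonality argument remains the best known in a large range of parameters. This leads to the following question.

\begin{quote}
\emph{Does the Dirichlet matrix obey the sparse singular value bound that SoS certifies for a random matrix? Can orthogonality be beaten for values of size $N^\sigma$ with $\sigma$ arbitrarily close to $1/2$?}
\end{quote}

\paragraph{Brief overview of results.}
We answer the second part affirmatively and unconditionally (Theorem~\ref{thm:main} and Corollary~\ref{cor:lv}). We answer the first part affirmatively under the generalized Lindel\"of hypothesis, or GLH (Theorem~\ref{thm:glh}). The table lists the quantity that $T$ must exceed, by a small power, for each bound to be nontrivial.

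\begin{center}
\begin{tabular}{lll}
\toprule
Matrix & Source & Threshold\\
\midrule
Gaussian or Dirichlet & fourth moment & $\eta N^2$\\
Gaussian & SoS certificate \cite{DHPT24} & $\eta^2N^2+N$\\
Dirichlet & Theorem~\ref{thm:main} & $\eta^{6/5}N^2+N$\\
Dirichlet, under GLH & Theorem~\ref{thm:glh} & $\eta^2N^2+N$\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Main Result: Sparse Singular Value Bounds}

We write $X\ll Y$ for $X=O(Y)$, and $X\lessapprox Y$ if $X\ll_\eps T^\eps Y$ for every $\eps>0$.

\paragraph{Summary of prior work.}
Applying the mean value theorem to $D$ and to $D^2$ gives the classical bounds.

\begin{fact}[Second and fourth moments]\label{fact:classical}
We have $\ssv(\eta)\lessapprox\min\{1,(\eta\Delta)^{1/2}\}$. If $|D(t)|\ge N^\sigma$ on a $1$-separated set $W\subseteq[0,T]$, then $|W|\lessapprox\min\{TN^{1-2\sigma},N^{4-4\sigma}\}$.
\end{fact}

The Hal\'asz--Montgomery method uses inner products between rows, and it needs $\sigma>3/4$ even under the Lindel\"of hypothesis. Guth and Maynard passed this barrier by estimating a cubic trace.

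\begin{fact}[\cite{GM26}]\label{fact:gm}
For $W$ as above, $|W|\lessapprox N^{2-2\sigma}+N^{18/5-4\sigma}+TN^{12/5-4\sigma}$.
\end{fact}

See \cite{CGL25} for a version with characters. Fact~\ref{fact:gm} improves on Fact~\ref{fact:classical} only when $\sigma>7/10$. A set that saturates the second moment has density $\eta=N^{1-2\sigma}$, so this corresponds to $\eta<N^{-2/5}$.

\paragraph{Main contribution.}
Our first theorem is nontrivial for densities up to $\Delta^{-5/6}$. This exceeds $N^{-2/5}$ when $T>N^{38/25}$, and it approaches $N^{-o(1)}$ as $T$ approaches $N^2$.

\begin{theorem}[Main result]\label{thm:main}
For $\sqrt T\le N\le T$ and $0<\eta\le 2$,
\[
\ssv(\eta)\lessapprox\Big(\frac{\eta^{6/5}N^2}{T}\Big)^{5/17}+\Big(\frac NT\Big)^{1/2}.
\]
\end{theorem}

GLH asserts that $L(\frac12+it,\chi)\ll_\eps(q(1+|t|))^\eps$ for every Dirichlet character $\chi$ modulo $q$.

\begin{theorem}[The random matrix bound under GLH]\label{thm:glh}
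Assume GLH. In the same range,
\[
\ssv(\eta)\lessapprox\Big(\frac{\eta^2N^2}{T}\Big)^{1/4}+\Big(\frac NT\Big)^{1/2}.
\]
\end{theorem}

Both terms agree with the bound certified in \cite{DHPT24} for $T$ Gaussian vectors in dimension $N$. GLH is a statement about character sums, whereas the coefficients of $D$ in Theorem~\ref{thm:glh} are arbitrary bounded numbers.

\paragraph{Limitations.}
We do not reach the threshold $\eta^2N^2$ unconditionally. Both theorems are far from Montgomery's conjecture $|W|\lessapprox N^{2-2\sigma}$. We also obtain nothing new for the zeros of $\zeta$ itself. Our gain occurs where the bounds from $D$ and $D^2$ meet, which is the critical case for $L$-functions of degree two. The critical case for $\zeta$ is where those from $D^2$ and $D^3$ meet.

\subsection{Applications of the Main Result}

\subsubsection{Large Values}

\begin{corollary}[Large values]\label{cor:lv}
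If $|D(t)|\ge N^\sigma$ on a $1$-separated set $W\subseteq[0,T]$, then
\[
|W|\lessapprox T^{6/11}N^{(27-34\sigma)/11}+T^{1/2}N^{3/2-2\sigma}.
\]
Under GLH, $|W|\lessapprox N^{2-2\sigma}+T^{1/2}N^{3-4\sigma}$.
\end{corollary}

Fix $\sigma\in(1/2,1)$ and take $T=N^{3-2\sigma}$. Both bounds of Fact~\ref{fact:classical} then equal $N^{4-4\sigma}$, and higher powers of $D$ give weaker bounds. Corollary~\ref{cor:lv} gives
\[
|W|\lessapprox N^{4-4\sigma-(2\sigma-1)/11}+N^{3-3\sigma},
\]
and a power saving persists for nearby $T$.

\subsubsection{Zero Density}

Let $f$ be a normalized Hecke eigen cusp form for $\mathrm{SL}_2(\mathbb Z)$. Let $N_f(\sigma,T)$ count the zeros of $L(s,f)$ with real part at least $\sigma$ and imaginary part in $[-T,T]$. Ivi\'c \cite{Ivi92} proved the analogue of Ingham's estimate,
\[
N_f(\sigma,T)\lessapprox T^{4(1-\sigma)/(3-2\sigma)}=T^{1-\frac{5(2\sigma-1)}{15-10\sigma}}.
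\]
The Guth--Maynard method has recently been applied to this problem \cite{Cos26}. Our bound is smaller than Ivi\'c's all the way to the critical line.

\begin{theorem}[Zero density]\label{thm:zd}
For fixed $1/2<\sigma\le 3/4$,
\[
N_f(\sigma,T)\lessapprox_{f,\sigma} T^{1-\frac{5(2\sigma-1)}{16-12\sigma}}.
\]
\end{theorem}

\subsubsection{Moments Between Two and Four}

Let $\mathsf m_p=\sup_b\frac1T\sum_{t=1}^{T}|D(t)/\sqrt N|^p$. For $2<p<4$, interpolating between the second and fourth moments gives $\mathsf m_p\lessapprox\Delta^{(p-2)/2}$.

\begin{theorem}[Beyond interpolation]\label{thm:moments}
Let $2<p<4$ and $\delta>0$. There is $c=c(p,\delta)>0$ such that $\mathsf m_p\ll_{p,\delta}\Delta^{(p-2)/2}\,T^{-c}$ whenever $T^{1/2+\delta}\le N\le T^{1-\delta}$. Under GLH, $\mathsf m_p\lessapprox\Delta^{(p-2)/4}+N^{p/2}/T$.
\end{theorem}

The conditional bound is the $p$-th power of the $2\to p$ norm bound certified for Gaussian matrices in \cite{DHPT24}.

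\paragraph{Organization.}
Section~\ref{sec:tech} explains the argument informally, and Section~\ref{sec:prelim} collects standard tools. Section~\ref{sec:proof} proves Theorems~\ref{thm:main} and~\ref{thm:glh}. Section~\ref{sec:apps} derives the applications.

\section{Techniques}\label{sec:tech}

This section is a sketch and is not used later. We ignore coprimality conditions and factors $T^{o(1)}$.

\paragraph{From large values to row averages.}
As in \cite{GM26}, we encode $W$ by the exponential sum $U(x)=|W|^{-1/2}\sum_{t\in W}e^{itx}$. It has mean square $1$ and is nearly constant at scale $1/T$. Expanding $\sum_{t\in W}|D(t)|^2$ and applying Cauchy--Schwarz gives $\ssv(\eta)^2\le\eta\Delta\cdot\cV(N)$, where
\[
\cV(M)=\mathop{\E}_{k\sim M}\Big|\mathop{\E}_{n\sim N}b_n\,U\big(\log\tfrac kn\big)\Big|^2 .
\]

\paragraph{First attempt: the large sieve.}
The trivial bound $\cV(N)\le1$ recovers the fourth moment estimate. The large sieve gives $\cV(M)\le T/(\eta MN)$ for $M\le T$, and at $M=N$ this recovers the second moment estimate. The large sieve bound improves as $M$ grows. It would therefore suffice to show that $\cV(N)$ is at most $\cV(Q)$, up to a small error, for some larger $Q$.

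\paragraph{Our approach: regrouping the variables.}
The certificates of \cite{DHPT24} get their strength from a good choice of matrix representation for a polynomial. We follow this idea. Expanding the square in $\cV(M)$ produces the terms
\begin{equation}\label{eq:term}
b_n\,U\big(\log\tfrac kn\big)\cdot\overline{b_m\,U\big(\log\tfrac km\big)} .
\end{equation}
We would like to pair each value of $U$ with the \emph{other} coefficient. For a random matrix, concentration would then bound the regrouped form. Here we use arithmetic, in two steps.

\paragraph{Step 1: sparsifying modulo $k$.}
For fixed $k$, the pairs $(n,m)$ form a complete bipartite graph. Put $a\approx MQ/N^2$ and $R\approx MQ/T$. Keep only the edges for which $anm\equiv r\pmod k$ for some $r\sim R$. Dirichlet characters diagonalize this graph, and its nontrivial singular values are bounded by character sums of length $R$. If these sums are at most $\theta R$, sparsifying changes $\cV(M)$ by at most $\theta M/N$.

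\paragraph{Step 2: switching the modulus.}
A surviving edge is a solution of $anm-qk=r$ with $q\approx Q$. Because $r$ is small,
\[
\frac kn\approx\frac{am}q\qquad\text{and}\qquad\frac km\approx\frac{an}q
\]
with relative error $1/T$. So \eqref{eq:term} is nearly $b_n\overline{U(\log\frac{an}q)}\cdot\overline{b_m}\,U(\log\frac{am}q)$, which is the regrouping we wanted. Now fix $q$ instead of $k$. The edges form the graph $anm\equiv r\pmod q$, and we can undo the sparsification. The result is
\[
\cV(M)\le\cV(Q)+\theta Q/N .
\]
Under GLH we have $\theta=R^{-1/2}$, so the error is $(Q/M)^{1/2}\Delta^{-1/2}$ at every scale. We can then climb from $M=N$ to $M=T$ in small steps.

\paragraph{Exceptional moduli.}
Without GLH, we have $\theta=R^{-1/6}$ for most moduli and no useful bound for the rest. The remaining moduli cannot simply be discarded, since $U$ may concentrate on the fractions that involve them. Instead we set $U$ to zero wherever such fractions cluster. A lattice point count shows that changing $U$ on a sparse set has little effect on its row averages, even if that set carries all of its mass.

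\paragraph{Example.}
Take $N=T^{3/5}$ and $\sigma=2/3$. Fact~\ref{fact:classical} gives $|W|\le T^{4/5}$, and Fact~\ref{fact:gm} is weaker. One switching step gives $T^{4/5-1/55}$. Under GLH the full climb gives $T^{7/10}$.

\paragraph{Related ideas.}
Passing to the complementary divisor is a classical device, central for instance to the asymptotic large sieve \cite{CIS11}. Replacing a full average by a selected family of Farey arcs recalls Jutila's circle method \cite{Jut92}. Using the large sieve to show that few moduli have a biased short character sum goes back to Linnik \cite{Lin42}.

\section{Preliminaries}\label{sec:prelim}

We write $n\sim N$ for $N<n\le2N$ and $\tau$ for the divisor function. The parameter $T$ is large and all integer variables are $T^{O(1)}$, so divisor functions are $\lessapprox1$. The set $W\subseteq[0,T]$ is nonempty and $1$-separated.

\subsection{Mean Values}

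\begin{fact}[{\cite[Theorem 9.4]{IK04}}]\label{fact:mvt}
$\sum_{t\in W}\big|\sum_{n\le X}c_nn^{it}\big|^2\ll(T+X)\log(2X)\sum_n|c_n|^2$.
\end{fact}

The next fact combines the mean value theorem of \cite{MV74} with Gallagher's lemma \cite[Lemma 1.4]{Mon71}.

\begin{fact}\label{fact:sample}
If $x_1,x_2,\dots$ are $\delta$-separated points in an interval of length $O(1)$, then
\[
\sum_j\Big|\sum_{t\in W}c_te^{itx_j}\Big|^2\ll(T+\delta^{-1})\sum_t|c_t|^2 .
\]
\end{fact}

\paragraph{Cells.}
A \emph{cell} is an interval $I_\nu=[\nu/T,(\nu+1)/T)$ with $\nu\in\mathbb Z$. As $(k,n)$ ranges over the coprime pairs with $k\sim K$ and $n\sim N$, the points $\log(k/n)$ are $1/(4KN)$-separated. Hence, if $KN\gg T$,
\begin{equation}\label{eq:cell}
\text{any interval of length $1/T$ contains $O(KN/T)$ of these points.}
\end{equation}

\subsection{Characters and Coprimality}

Write $S_\chi(x)=\sum_{r\le x}\chi(r)$.

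\begin{fact}[{See \cite[Chapters 5, 7 and 12]{IK04}}]\label{fact:char}
\leavevmode
\begin{enumerate}
\item[(i)] (P\'olya--Vinogradov.) If $\psi$ is primitive of conductor $f>1$, then $S_\psi(x)\ll\sqrt f\log f$.
\item[(ii)] (Large sieve.) $\sum_\psi\big|\sum_{r\le X}c_r\psi(r)\big|^2\ll(F^2+X)\sum_r|c_r|^2$, where $\psi$ ranges over the primitive characters of conductor at most $F$.
\item[(iii)] Under GLH, $S_\chi(x)\ll_\eps x^{1/2}(kx)^\eps$ for every nonprincipal $\chi$ modulo $k$.
\end{enumerate}
\end{fact}

Let $\xi$ be a uniformly random residue modulo the product of all primes up to $T^4$. For $a,n,m\le T^4$,
\begin{equation}\label{eq:xi}
\frac{\varphi(anm)}{anm}=\E_\xi\big[\one_{(\xi,a)=1}\one_{(\xi,n)=1}\one_{(\xi,m)=1}\big].
\end{equation}
For fixed $a$, this kernel is therefore positive semidefinite in $(n,m)$. Keeping only the event that $\xi$ is a unit and applying Mertens' theorem gives
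\begin{equation}\label{eq:psd}
\sum_{n,m}\frac{\varphi(anm)}{anm}f_n\overline{f_m}\ \gg\ \frac1{\log T}\Big|\sum_nf_n\Big|^2 .
\end{equation}

\section{Bounds for Sparse Singular Values}\label{sec:proof}

We first state the two estimates that imply the main theorems. Their proofs occupy the subsections that follow.

\begin{definition}[Row averages]
Call $U(x)=\sum_{t\in W}u_te^{itx}$ \emph{admissible} if $|u_t|\le|W|^{-1/2}$ for all $t$. For any function $G$ on $\mathbb R$, put
\[
\avg_{b,G}(k,a)=\frac1N\sum_{n\sim N,\ (n,k)=1}b_n\,G\Big(\log\frac k{an}\Big).
\]
Taking suprema over admissible $U$ and over $|b_n|\le1$, define
\[
\cV_N(M)=\sup\frac1M\sum_{k\sim M}|\avg_{b,U}(k,1)|^2,\qquad
\cV_N(M,A)=\sup\frac1{MA}\sum_{\substack{k\sim M,\ a\sim A\\(k,a)=1}}|\avg_{b,U}(k,a)|^2 .
\]
\end{definition}

Admissibility is preserved by translation, by $U(x)\mapsto\overline{U(-x)}$, and by the derivative $\partial=\frac1T\frac d{dx}$. Translation invariance gives $\cV_N(M,A)\ll\cV_N(M)$ for $A\ge1$. For $M\ge N\ge\sqrt T$, Cauchy--Schwarz and Fact~\ref{fact:sample} give $\cV_N(M)\ll1$.

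From now on, $\kappa=1/6$ in the unconditional case and $\kappa=1/2$ under GLH.

\begin{proposition}[Switching inequality]\label{prop:switch}
Let $\sqrt T\le N\le T$ and $N\le M\le Q\le T^2$. Suppose that $A=MQ/N^2$ is at least $\log^3T$. Then
\[
\cV_N(M)\lessapprox\sup_{Q/8\le Q'\le 8Q}\cV_N(Q',A)+\frac QN\Big(\frac T{MQ}\Big)^{\kappa}.
\]
\end{proposition}

\begin{lemma}[Large sieve bound]\label{lem:end}
If $N\le T$ and $1\le Q,A\le T^{4}$, then
\[
\cV_N(Q,A)\lessapprox\Big(1+\frac T{QA}\Big)\frac T{N|W|}.
\]
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:glh}]
Both bounds increase with $\eta$, so we may assume $|W|=\eta T$. Let $U(x)=|W|^{-1/2}\sum_{t\in W}e^{itx}$. Expanding the square and extracting the greatest common divisor $g$ gives
\[
\sum_{t\in W}|D(t)|^2=|W|^{1/2}\sum_{g\le2N}\ \sum_{\substack{k,n\sim N/g\\(k,n)=1}}b_{gk}\overline{b_{gn}}\,U\Big(\log\frac kn\Big).
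\]
If $g>\sqrt\Delta$, the inner sum is $\ll(N/g)\sqrt T$ by Cauchy--Schwarz and Fact~\ref{fact:sample}. If $g\le\sqrt\Delta$, it is $\ll(N/g)^2v_g^{1/2}$, where $v_g=\cV_{N/g}(N/g)$. In this case $N/g\ge\sqrt T$. Therefore
\begin{equation}\label{eq:reduce}
\frac1{NT}\sum_{t\in W}|D(t)|^2\lessapprox\sqrt\eta+\sqrt{\eta\Delta}\sum_{g\le\sqrt\Delta}\frac{v_g^{1/2}}{g^2}.
\end{equation}

\emph{The unconditional case.} Let $\log^3T\le P\le T$. Apply Proposition~\ref{prop:switch} at length $N/g$, with $M=N/g$ and $Q=PM$, so that $A=P$. Then apply Lemma~\ref{lem:end}. This gives
\[
v_g\lessapprox P^{5/6}\Big(\frac{g^2}\Delta\Big)^{1/6}+\frac g{\eta N}+\frac{g^2}{\eta\Delta P^2}.
\]
With $X=\eta\Delta^{5/6}$, the right side of \eqref{eq:reduce} is thus
\[
\lessapprox X^{1/2}P^{5/12}+(N/T)^{1/2}+P^{-1}.
\]
If $X\le1$, the choice $P=X^{-6/17}\log^3T$ gives $X^{6/17}+(N/T)^{1/2}$, which is the claimed bound. If $X>1$, the claim follows from Fact~\ref{fact:mvt}.

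\emph{Under GLH.} Fix a small $\delta>0$. For $N\le M\le T$, apply Proposition~\ref{prop:switch} with $Q=T^\delta M$. It bounds $\cV_N(M)$ by $\cV_N(Q',A)+T^{\delta/2}\Delta^{-1/2}$ for some $Q'\ge T^\delta M/8$. Start from $M=N$. While $Q'<T$, use $\cV_N(Q',A)\ll\cV_N(Q')$ and repeat. After $O(1/\delta)$ steps we have $Q'\ge T$, and Lemma~\ref{lem:end} applies. Since $\delta$ is arbitrary,
\[
\cV_N(N)\lessapprox\Delta^{-1/2}+(\eta N)^{-1}.
\]
At length $N/g$, this bound is multiplied by $g$. So \eqref{eq:reduce} is $\lessapprox\eta^{1/2}\Delta^{1/4}+(N/T)^{1/2}$.
\end{proof}

\subsection{The Large Sieve Bound}

\begin{proof}[Proof of Lemma~\ref{lem:end}]
Let $D_d(t)=\sum_{n\sim N,\,d\mid n}b_nn^{-it}$. By M\"obius inversion,
\[
N\cdot\avg_{b,U}(q,a)=\sum_{d\mid q}\mu(d)\sum_{t\in W}u_tD_d(t)(q/a)^{it}.
\]
Apply Cauchy--Schwarz in $d$, and then drop the condition $d\mid q$. The points $\log(q/a)$ are $1/(4QA)$-separated. By Facts~\ref{fact:sample} and~\ref{fact:mvt},
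\[
N^2\sum_{q,a}|\avg_{b,U}(q,a)|^2\lessapprox\frac{T+QA}{|W|}\sum_{d\le2N}\sum_{t\in W}|D_d(t)|^2\lessapprox\frac{T+QA}{|W|}\sum_{d\le2N}\frac{TN}d .
\]
Dividing by $N^2QA$ proves the lemma.
\end{proof}

\subsection{The Switching Inequality}

We use three lemmas, proved in Sections~\ref{sec:graph}--\ref{sec:sparse}. For a parameter $R\ge1$, define
\[
\lambda_k=R^{-1/2}+\max_{\chi\ne\chi_0\ (\mathrm{mod}\ k)}\ \max_{1\le x\le2R}\frac{|S_\chi(x)|}{\sqrt{Rx}} .
\]
For a vector $f$ indexed by $n\sim N$, write $\|f\|_k^2=\sum_{(n,k)=1}|f_n|^2$. The first lemma is a mixing lemma for the congruence graph.

\begin{lemma}[Congruence graphs]\label{lem:graph}
Let $k\ge N/8$ and $a\ge1$ be integers, and let $\gamma:[R,2R]\to[0,1]$ be monotone. For all vectors $f,h$,
\[
\sum_{n,m\sim N}\ \sum_{\substack{r\sim R,\ (r,anm)=1\\ r\equiv anm\ (\mathrm{mod}\ k)}}\gamma(r)f_nh_m
=\frac{\one_{(a,k)=1}}k\Big(\int_R^{2R}\gamma\Big)\sum_{(nm,k)=1}\frac{\varphi(anm)}{anm}f_nh_m+\mathcal E,
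\]
where $|\mathcal E|\lessapprox\lambda_kR\,\|f\|_k\|h\|_k$.
\end{lemma}

\begin{lemma}[Exceptional moduli]\label{lem:exc}
Let $\eps>0$, $T^\eps\le R\le T^3$, $K\le T^3$ and $\theta=R^{-\kappa}$. Then
\[
\sum_{k\le K,\ \lambda_k>T^\eps\theta}\lambda_k\ \ll_\eps\ T^\eps\theta^3K .
\]
\end{lemma}

\begin{lemma}[Sparse sets of cells]\label{lem:sparse}
Let $\sqrt T\le N\le T$ and $K\ge N/8$. Let $H\ge0$ take the constant value $H_\nu$ on the cell $I_\nu$. Suppose that $\sum_\nu H_\nu^2\le T$ and that at most $\phi T$ of the $H_\nu$ are nonzero. Then, for every real $x_0$ and either sign,
\[
\frac1K\sum_{k\sim K}\Big(\frac1N\sum_{n\sim N,\ (n,k)=1}H\Big(x_0\pm\log\frac kn\Big)\Big)^2\ll\phi^{1/2}+\Delta^{-1}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:switch}]
Fix $\eps>0$; implied constants may depend on it. Put
\[
Z=T^\eps,\qquad R=\frac{MQ}{TZ},\qquad\theta=R^{-\kappa},\qquad J=\lceil100/\eps\rceil .
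\]
It suffices to prove the inequality with a loss of $Z^{O(1)}$. If $R<Z$, this follows from $\cV_N(M)\ll1$, so assume $R\ge Z$.

Fix $b$ and an admissible $U$. In this proof, $a$ ranges over the primes with $a\sim A$, and
\[
n,m\sim N,\qquad M/2<k\le4M,\qquad Q/8<q\le16Q .
\]
All the points $\log(k/n)$ and $\log(am/q)$ lie within $O(1)$ of $\log(M/N)$, and we consider only cells in this window. Let $U_\nu^*=\max_{j\le J}\sup_{I_\nu}|\partial^jU|$. Applying Fact~\ref{fact:sample} separately to even and odd $\nu$ gives
\begin{equation}\label{eq:ustar}
\sum_\nu(U_\nu^*)^2\ll T .
\end{equation}

\paragraph{Step 1: Removing the bad cells.}
Define the load of a cell by
\[
\rho_\nu=\frac T{MN}\sum_{\substack{(k,n)=1\\\log(k/n)\in I_\nu}}\lambda_k\ +\ \frac T{AQN}\sum_a\sum_{\substack{(q,m)=1\\\log(am/q)\in I_\nu}}\lambda_q .
\]
By \eqref{eq:cell}, the moduli with $\lambda\le Z\theta$ contribute at most $CZ\theta$ to each load, for an absolute constant $C$. By Lemma~\ref{lem:exc}, the other moduli contribute $O(Z\theta^3T)$ to $\sum_\nu\rho_\nu$. Call a cell \emph{bad} if $\rho_\nu>(C+1)Z\theta$, and \emph{good} otherwise. There are $O(\theta^2T)$ bad cells, and by \eqref{eq:ustar},
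\begin{equation}\label{eq:load}
\sum_{\nu\text{ good}}\rho_\nu(U_\nu^*)^2\ll Z\theta T .
\end{equation}

Fix a smooth $w_0:\mathbb R\to[0,1]$ that equals $1$ on $[0,1]$ and is supported in $[-1,2]$. Set
\[
G(x)=U(x)\prod_{\nu\text{ bad}}\big(1-w_0(Tx-\nu)\big).
\]
For $j\le J$, we have $|\partial^jG|\ll U_\nu^*$ on $I_\nu$, and $\partial^jG$ vanishes on the bad cells. The difference $\partial^j(U-G)$ is supported on the bad cells and their neighbors. Lemma~\ref{lem:sparse}, with $\phi\ll\theta^2$, therefore gives
\begin{equation}\label{eq:remove}
\frac1K\sum_{k\sim K}\Big(\frac1N\sum_{(n,k)=1}\Big|\partial^j(U-G)\Big(x_0\pm\log\frac kn\Big)\Big|\Big)^2\ll\theta+\Delta^{-1}
\end{equation}
for all $x_0$ and all $K\ge N/8$.

Fix a smooth $\omega\ge0$ that equals $1$ on $[0,\log2]$ and is supported in $(-\log2,\log4)$. We will estimate the sum
\[
\cX=\sum_{\substack{anm-qk=r\\ r\sim R,\ (r,anm)=1}}\omega\Big(\log\frac kM\Big)\,b_nG\Big(\log\frac kn\Big)\,\overline{b_mG\Big(\log\frac km\Big)}
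\]
in two ways. The ranges of $k$ and $q$ impose no restriction here. The first is implied by the support of $\omega$, and the second then follows from the equation.

\paragraph{Step 2: A lower bound modulo $k$.}
For fixed $a$ and $k$, the equation says exactly that $r\equiv anm\pmod k$. Apply Lemma~\ref{lem:graph} with $\gamma=1$, $f_n=b_nG(\log(k/n))$ and $h=\overline f$. By \eqref{eq:load}, the error terms total
\[
\ll ZR\cdot A\cdot\frac{MN}T\sum_{\nu\text{ good}}\rho_\nu(U_\nu^*)^2\ll Z^2\theta\,ARMN .
\]
By \eqref{eq:psd}, every main term is nonnegative. Since $A\ge\log^3T$, each $k$ is coprime to $\gg A/\log T$ of the primes $a$. Keeping only $k\sim M$, we obtain
\begin{equation}\label{eq:lower}
\frac1M\sum_{k\sim M}|\avg_{b,G}(k,1)|^2\ll\log^2T\,\Big(\frac{|\cX|}{ARN^2}+Z^2\theta\frac MN\Big).
\end{equation}

\paragraph{Step 3: Eliminating $k$.}
For fixed $a$ and $q$, the equation says that $r\equiv anm\pmod q$ and that $k$ is the positive integer $(anm-r)/q$. Put $z=rT/(anm)\le2/Z$ and $y(z)=\log(1-z/T)$. Put also
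\[
x_1=\log\frac{am}q,\qquad x_2=\log\frac{an}q,\qquad x_3=\log\frac{anm}{qM}.
\]
The summand of $\cX$ is then $b_n\overline{b_m}\,\Phi(z)$, where
\[
\Phi(z)=G(x_1+y(z))\,\overline{G(x_2+y(z))}\,\omega(x_3+y(z)).
\]
Expand $\Phi$ about $z=0$ to order $J-1$. The remainder is $O(TZ^{-J})$, so its total contribution to $\cX$ is $O(T^{-10})$. The Taylor polynomial is a sum of $O(1)$ terms
\[
c\cdot z^\ell\ \partial^{j_1}G(x_1)\ \overline{\partial^{j_2}G(x_2)}\ \partial^{j_3}\omega(x_3)
\]
with constants $c=O(1)$ and with $\ell,j_1,j_2,j_3<J$. We separate the variables by writing
\[
z=\frac r{2R}\cdot\frac Nn\cdot\frac Nm\cdot\frac{2RT}{aN^2},\qquad
\partial^{j_3}\omega(x_3)=\int_{\mathbb R}\Omega(s)\,n^{is}m^{is}\Big(\frac a{qM}\Big)^{is}ds .
\]
Each of the four factors of $z$ lies in $[0,1]$, and $\int|\Omega|\ll1$. Consequently
\begin{equation}\label{eq:separated}
|\cX|\ll T^{-10}+\sup\ \sum_{a,q}\Bigg|\sum_{n,m}\ \sum_{\substack{r\sim R,\ (r,anm)=1\\ r\equiv anm\ (\mathrm{mod}\ q)}}\Big(\frac r{2R}\Big)^\ell\ b_n'\,\overline{\partial^{j_2}G\Big(\log\frac{an}q\Big)}\ b_m''\,\partial^{j_1}G\Big(\log\frac{am}q\Big)\Bigg| .
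\end{equation}
The supremum is over $\ell,j_1,j_2<J$ and over sequences $b',b''$ that are bounded by $1$ and do not depend on $a$ or $q$.

\paragraph{Step 4: An upper bound modulo $q$.}
Apply Lemma~\ref{lem:graph} with modulus $q$ to each inner sum of \eqref{eq:separated}. By \eqref{eq:load}, the error terms total
\[
\ll ZR\cdot\frac{AQN}T\sum_{\nu\text{ good}}\rho_\nu(U_\nu^*)^2\ll Z^2\theta\,ARQN .
\]
In the main terms, insert \eqref{eq:xi} and absorb $\one_{(\xi,n)=1}$ and $\one_{(\xi,m)=1}$ into $b'$ and $b''$. For each $\xi$, the sums over $n$ and $m$ now factor. By Cauchy--Schwarz, the main terms total
\[
\ll\frac RQ\ \sup_{j<J,\ |b_n'|\le1}\ \sum_{(a,q)=1}\Big|\sum_{(n,q)=1}b_n'\,\overline{\partial^jG\Big(\log\frac{an}q\Big)}\Big|^2 .
\]
Split $q$ into dyadic ranges, and use \eqref{eq:remove} with $x_0=\log a$ to replace $G$ by $U$. The function $\widetilde U(x)=\overline{(\partial^jU)(-x)}$ is admissible, and the sum over $n$ becomes $N\cdot\avg_{b',\widetilde U}(q,a)$. Hence
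\begin{equation}\label{eq:upper}
\frac{|\cX|}{ARN^2}\ll\sup_{Q/8\le Q'\le8Q}\cV_N(Q',A)+\Delta^{-1}+Z^2\theta\frac QN .
\end{equation}

\paragraph{Putting the bounds together.}
Combine \eqref{eq:lower} and \eqref{eq:upper}, and use \eqref{eq:remove} with $j=0$ to replace $G$ by $U$ in \eqref{eq:lower}. Since $\kappa\le1/2$ and $Q\ge M$,
\[
\theta\frac QN\ \ge\ \frac QN\Big(\frac T{MQ}\Big)^{1/2}\ \ge\ \Delta^{-1/2}\ \ge\ \Delta^{-1}.
\]
So every error term is $\ll Z^3\theta Q/N$. Finally, $\theta\le Z(T/MQ)^\kappa$.
\end{proof}

\subsection{Congruence Graphs}\label{sec:graph}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
A prime dividing both $k$ and $anm$ would divide $r$. So only terms with $(anm,k)=1$ occur, and characters modulo $k$ detect the congruence. We also have
\[
\one_{(r,anm)=1}=\sum_{c\mid a,\ d\mid n,\ e\mid m}\mu(c)\mu(d)\mu(e)\,\one_{[c,d,e]\mid r},
\]
where brackets denote the least common multiple. The left side of the lemma thus equals
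\[
\sum_{c\mid a}\ \sum_{d,e\le2N}\frac{\mu(c)\mu(d)\mu(e)}{\varphi(k)}\sum_{\chi}\chi(a)\Big(\sum_{d\mid n}f_n\chi(n)\Big)\Big(\sum_{e\mid m}h_m\chi(m)\Big)\Gamma_{[c,d,e]}(\chi),
\]
where $\Gamma_L(\chi)=\sum_{r\sim R,\,L\mid r}\gamma(r)\overline\chi(r)$. Only $L$ coprime to $k$ contribute. For such $L$ we claim that
\begin{equation}\label{eq:gamma}
\Gamma_L(\chi)=\one_{\chi=\chi_0}\,\frac{\varphi(k)}{kL}\int_R^{2R}\gamma\ +\ O\big(\tau(k)\lambda_kRL^{-1/2}\big).
\end{equation}
For $\chi\ne\chi_0$, partial summation gives $\Gamma_L(\chi)\ll\max_{x\le2R/L}|S_\chi(x)|\ll\lambda_kRL^{-1/2}$. For $\chi_0$, detect $(r,k)=1$ by M\"obius inversion and compare each monotone sum with its integral. The error is $\ll\tau(k)\min\{1,R/L\}\le\tau(k)(R/L)^{1/2}$, which suffices because $\lambda_k\ge R^{-1/2}$.

The main term of \eqref{eq:gamma} produces the main term of the lemma, since
\[
\sum_{c\mid a,\ d\mid n,\ e\mid m}\frac{\mu(c)\mu(d)\mu(e)}{[c,d,e]}=\frac{\varphi(anm)}{anm}.
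\]
To bound the error, let $\alpha_d$ and $\beta_e$ be the $\|\cdot\|_k$ norms of $f$ and $h$ restricted to the multiples of $d$ and of $e$. Each residue class modulo $k$ contains $O(1)$ integers $n\sim N$. Cauchy--Schwarz and the orthogonality of characters give
\[
|\mathcal E|\lessapprox\lambda_kR\sum_{d,e}\frac{\alpha_d\beta_e}{\sqrt{[d,e]}}
\le\lambda_kR\sum_g\Big(\sum_{d'}\frac{\alpha_{gd'}}{\sqrt{d'}}\Big)\Big(\sum_{e'}\frac{\beta_{ge'}}{\sqrt{e'}}\Big),
\]
where $g=(d,e)$. By Cauchy--Schwarz, the sum over $g$ is
\[
\ll\log T\,\Big(\sum_d\tau(d)\alpha_d^2\Big)^{1/2}\Big(\sum_e\tau(e)\beta_e^2\Big)^{1/2}\lessapprox\|f\|_k\|h\|_k.\qedhere
\]
\end{proof}

\subsection{Exceptional Moduli}

\begin{proof}[Proof of Lemma~\ref{lem:exc}]
Under GLH, the sum is empty for large $T$ by Fact~\ref{fact:char}(iii). Now let $\theta=R^{-1/6}$. For a primitive character $\psi$ and a power of two $X\le4R$, put
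\[
\lambda(\psi,X)=\max_{x\le X}\frac{|S_\psi(x)|}{\sqrt{RX}} .
\]
If $\psi$ induces $\chi$ modulo $k$, then $S_\chi(x)=\sum_{d\mid k}\mu(d)\psi(d)S_\psi(x/d)$. So if $\lambda_k>T^\eps\theta$, there are $X$ and a primitive $\psi$, with conductor $f>1$ dividing $k$, such that $\lambda_k\le3\tau(k)\lambda(\psi,X)$. For large $T$ this forces $\lambda(\psi,X)>T^{\eps/2}\theta$.

Fix $X$ and a dyadic range $f\sim F$; there are $O(\log^2T)$ choices. By Fact~\ref{fact:char}(i), we may assume $F\ge\theta^2RX=R^{2/3}X$. For each fixed integer $j\ge1$,
\begin{equation}\label{eq:moment}
\sum_{f\sim F}\ \sum_{\psi}\lambda(\psi,X)^{2j}\lessapprox_j\frac{F^2+X^j}{R^j}.
\end{equation}
To see this, remove the maximum using
\[
\max_{x\le X}|S_\psi(x)|\le\int_{-1/2}^{1/2}\Big|\sum_{r\le X}\psi(r)e^{2\pi ir\alpha}\Big|\min\{X,|\alpha|^{-1}\}\,d\alpha
\]
and H\"older's inequality. Then apply Fact~\ref{fact:char}(ii) to the $j$-th power of the inner sum, which has length $X^j$ and coefficients $\lessapprox_j1$.

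Each conductor $f\sim F$ divides at most $K/F$ of the moduli $k\le K$. Also, $\lambda\le\theta^{1-2j}\lambda^{2j}$ whenever $\lambda\ge\theta$. By \eqref{eq:moment}, the pair $(X,F)$ therefore contributes
\[
\lessapprox_j K\theta\,R^{-2j/3}\big(F+X^j/F\big).
\]
Let $j$ be the least integer with $j\ge4$ and $F\le R^{(2j-1)/3}$. Then $j=O(1/\eps)$. If $j=4$, we have $X^4/F\le X^3R^{-2/3}\ll R^{7/3}$. If $j\ge5$, minimality gives $F>R^{(2j-3)/3}$, so $X^j/F\ll_jR^{(j+3)/3}$. In both cases $F+X^j/F\ll_jR^{(2j-1)/3}$. The contribution is thus $\lessapprox K\theta R^{-1/3}=K\theta^3$.
\end{proof}

\subsection{Sparse Sets of Cells}\label{sec:sparse}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
For $k,k'\sim K$, let $\cN(k,k')$ count the pairs $n,n'\sim N$ with
\[
(n,k)=(n',k')=1\qquad\text{and}\qquad|kn'-k'n|\le4KN/T .
\]
This inequality holds whenever the points $x_0\pm\log(k/n)$ and $x_0\pm\log(k'/n')$ share a cell.

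\paragraph{Most pairs of rows have the expected overlap.}
We claim that for every $k$,
\begin{equation}\label{eq:rows}
\sum_{k':\ \cN(k,k')>66\Delta}\cN(k,k')\ll K .
\end{equation}
The term $k'=k$ is $O(N)=O(K)$, because it forces $|n-n'|\le4$. Let $k'\ne k$. The pairs counted are lattice points in the parallelogram $|x|\le2N$, $|ky-k'x|\le4KN/T$, whose area is at most $32\Delta$. If it contains two linearly independent lattice points, Pick's theorem shows that it contains at most $64\Delta+2\le66\Delta$ of them.

So suppose $\cN(k,k')\sim S$ with $S\ge66\Delta$. Then all the pairs are positive multiples of one primitive vector $(h,h')$, and some multiplier is at least $S$. It follows that
\[
h\le2N/S,\qquad(h,k)=1,\qquad0<|kh'-k'h|\le4KN/(TS).
\]
Here $kh'-k'h\ne0$ because the reduced fractions $k/n$ and $k'/n'$ are distinct. The numbers $h$ and $kh'-k'h$ determine $k'$ modulo $k$, and hence determine $k'$. So there are $O(K\Delta/S^2)$ such $k'$, and they contribute $O(K\Delta/S)$. Summing over dyadic $S\ge66\Delta$ proves \eqref{eq:rows}.

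\paragraph{Duality.}
For $g=(g_k)_{k\sim K}\ge0$, write $\|g\|_p^p=\frac1K\sum_kg_k^p$ and
\[
(\mathcal Ag)_\nu=\frac T{KN}\sum_{\substack{(k,n)=1\\ x_0\pm\log(k/n)\in I_\nu}}g_k .
\]
By \eqref{eq:cell}, $\max_\nu(\mathcal Ag)_\nu\ll\max_kg_k$. By \eqref{eq:rows} and the symmetry of $\cN$,
\begin{equation}\label{eq:ultra}
\frac1T\sum_\nu(\mathcal Ag)_\nu^2\le\frac1{K^2\Delta}\sum_{k,k'}\cN(k,k')g_kg_{k'}\ll\|g\|_1^2+\Delta^{-1}\|g\|_2^2 .
\end{equation}
The square root of the quantity in the lemma is the supremum of $\frac1T\sum_\nu H_\nu(\mathcal Ag)_\nu$ over $g\ge0$ with $\|g\|_2=1$. Split $g$ at height $B=\phi^{-1/4}$. Since $\frac1T\sum_\nu H_\nu\le\phi^{1/2}$, the part below $B$ contributes $O(B\phi^{1/2})$. The part above $B$ has $\|\cdot\|_1$ norm at most $1/B$. By Cauchy--Schwarz and \eqref{eq:ultra}, it contributes $O(B^{-1}+\Delta^{-1/2})$. The total is $O(\phi^{1/4}+\Delta^{-1/2})$.
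\end{proof}

\section{Applications: Large Values, Zero Density, and Moments}\label{sec:apps}

\subsection{Large Values}

\begin{proof}[Proof of Corollary~\ref{cor:lv}]
Let $\eta=|W|/T$. By hypothesis, $\eta N^{2\sigma-1}\le\ssv(\eta)$. Theorem~\ref{thm:main} then gives
\[
\eta\lessapprox\Delta^{5/11}N^{-17(2\sigma-1)/11}+(N/T)^{1/2}N^{1-2\sigma},
\]
which is the first claim. This argument needs only the averaged hypothesis
\begin{equation}\label{eq:avg}
|W|\,N^{2\sigma}\lessapprox\sum_{t\in W}|D(t)|^2 .
\end{equation}

Under GLH, Theorem~\ref{thm:glh} gives $|W|\lessapprox T^{1/2}N^{3-4\sigma}+T^{1/2}N^{3/2-2\sigma}$. For $\sigma\le3/4+\eps$, the second term is at most $N^{2\eps}$ times the first. For $\sigma>3/4+\eps$, the Lindel\"of hypothesis for $\zeta$ gives $|W|\lessapprox N^{2-2\sigma}$ by the Hal\'asz--Montgomery method \cite{HT69}, \cite[Chapter 8]{Mon71}.
\end{proof}

\subsection{Zero Density}

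We use the standard zero-detection method, whose inputs are Deligne's bound and Good's second moment estimate. The following form is derived in \cite[Section 2]{CDV23}, where the parameter $Y$ is eventually set equal to $T$.

\begin{fact}[Zero detection]\label{fact:detect}
Let $1/2<\sigma<1$, $\sqrt T\le Y\le T$, and let $\eps>0$ be small. There are a $1$-separated set $W\subseteq[-T,T]$ and a length $L\in[T^\eps,Y\log^2Y]$ with the following properties, up to factors $T^{O(\eps)}$.
\begin{enumerate}
\item[(i)] $N_f(\sigma,T)\ll|W|+TY^{1-2\sigma}$.
\item[(ii)] For each integer $j\ge1$ with $L^j\le T^3$, inequality \eqref{eq:avg} holds for some Dirichlet polynomial of length $N\asymp L^j$ with coefficients bounded by $1$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:zd}]
Take $Y=T^{5/(16-12\sigma)}$, so that $\sqrt T\le Y\le T^{5/7}$. We must show that $|W|\ll T^{1+O(\eps)}Y^{1-2\sigma}$. Translating $W$ only twists the coefficients, so we may assume $W\subseteq[0,2T]$.

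Let $j$ be least with $L^j\ge Y^{1/2}$. The corresponding length satisfies $Y^{1/2}\ll N\ll Y\log^2Y$. If $N\le\sqrt{2T}$, use the power $2j$ and Fact~\ref{fact:mvt}. This gives
\[
|W|\ll T^{1+O(\eps)}N^{2-4\sigma}\ll T^{1+O(\eps)}Y^{1-2\sigma}.
\]
Otherwise apply Corollary~\ref{cor:lv} under the hypothesis \eqref{eq:avg}. For $\sigma\le3/4$, both of its terms are nondecreasing in $N$, so
\[
|W|\ll T^{O(\eps)}\big(T^{6/11}Y^{(27-34\sigma)/11}+T^{1/2}Y^{3/2-2\sigma}\big).
\]
The first term equals $TY^{1-2\sigma}$ by the choice of $Y$. The second is smaller because $Y\le T$.
\end{proof}

\subsection{Moments Between Two and Four}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Let $\eta(\beta)$ be the fraction of integers $1\le t\le T$ with $|D(t)|\ge\beta\sqrt N$. By dyadic decomposition, the $p$-th moment is $\lessapprox1+\max_\beta\beta^p\eta(\beta)$, where $1\le\beta\ll\sqrt N$.

Write $\beta^2=\Delta x$. Fact~\ref{fact:classical} and Corollary~\ref{cor:lv} give
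\[
\frac{\beta^p\eta(\beta)}{\Delta^{(p-2)/2}}\lessapprox x^{p/2}\min\Big\{x^{-1},\ x^{-2},\ \Delta^{-1/11}x^{-17/11}+(N/T)^{1/2}x^{-1}\Big\}.
\]
If $x\notin[T^{-\delta/20},T^{\delta/20}]$, one of the first two entries saves a power of $T$, because $2<p<4$. Otherwise the third entry does, because $\Delta\ge T^{2\delta}$ and $N/T\le T^{-\delta}$. This proves the unconditional claim.

Under GLH, the same two results give
\[
\eta(\beta)\lessapprox\min\{\beta^{-2},\Delta^{1/2}\beta^{-4}\}+(N/T)\beta^{-2}.
\]
After multiplication by $\beta^p$, the first term is largest at $\beta^2=\Delta^{1/2}$ and the second at $\beta^2\asymp N$. The resulting values are $\Delta^{(p-2)/4}$ and $O(N^{p/2}/T)$.
\end{proof}

\end{document}
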